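# Bridge number, width and trunk are computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a link in $S^3$ has a Morse position whose maxima and minima occur in a prescribed order. We deduce that the bridge number, Gabai width and trunk of every link are computable, and that a thin position can be constructed. The proof combines meridional almost normal surfaces with an effective finiteness theorem for normal spheres that requires no hypothesis on tori.

## 1. Introduction

A *Morse position* of a link $L$ is a representative in $\mathbb R^3$ on which height has finitely many local extrema, at distinct heights, and is strictly monotone between them. Its *pattern* $p$ lists the heights of the extrema in cyclic order along each component. Only the relative order of the heights matters, so a pattern is a finite combinatorial object. We say that $L$ *realises* $p$.

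Let $n_p(t)$ be the number of monotone arcs crossing a noncritical height $t$. Let $b(p)$ be the number of maxima and let $\operatorname{tr}(p)=\max_t n_p(t)$. Let $w(p)$ be the sum of $n_p(t)$, with one $t$ chosen between each two consecutive critical heights. The minima of these quantities over the patterns realised by $L$ are Schubert's *bridge number*, Ozawa's *trunk* and Gabai's *width*. A position of minimal width is a *thin position*.

### Previous results

Bachman [1] gave an algorithm that either computes the bridge number of a hyperbolic knot or detects a closed incompressible surface in its complement. Wilson [19] proved that weakly incompressible bridge surfaces can be made almost normal in a suitable triangulation. The strongest algorithmic result I know is Coward's [3]: the bridge number of a *hyperbolic knot* is computable. His proof uses angled ideal triangulations to control normal tori, and does not apply to satellite knots.

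Howards, Rieck and Schultens [7] posed the problem of finding an algorithm for width. Lee [9] expressed width as a minimum over all diagrams of a computable quantity, which gives upper bounds. I know of no algorithm for width or trunk even for hyperbolic knots. One difficulty is that thin levels of a thin position can be compressible [2].

### New results

**Theorem A.** *There is an algorithm that, given a diagram of any link $L\subset S^3$ and a pattern $p$, decides whether $L$ realises $p$. There are algorithms that compute the bridge number, width and trunk of $L$ and construct positions attaining them.*

This solves the width problem of [7] and removes the hypotheses from Coward's computability theorem. No efficiency is claimed. The main new tool is the following theorem, whose terms are defined in §4.

**Theorem B.** *There is a computable function $f$ with the following property. Suppose a link $L$ is a subcomplex of a cellulation of $S^3$ with at most $n$ cells. Let $S$ be a normal surface consisting of at most $n$ spheres, with $|S\cap L|\le n$. Then the triple $(S^3,L,S)$ has a triangulation with at most $f(n)$ simplices.*

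The weight of $S$ is unrestricted. The finiteness is up to homeomorphism, which absorbs twisting along tori.

### Sources of the method

From Wilson [19] we take the idea of placing the vertices on the link at the extrema of the given position, and then thinning the whole 1-skeleton to obtain almost normal meridional surfaces. This builds on work of Rubinstein [11], Thompson [15] and Stocking [14]. Our thinning moves follow Scharlemann–Thompson [13] and Hayashi–Shimokawa [6]. The device of deleting strands is as in Wu [20], and Lemma 14 is related to Scharlemann–Schultens [12]. Section 4 uses parallelity bundles, as in Lackenby [8]. For atoroidal manifolds, Li [10] controlled normal tori by Dehn twisting.

### Conventions and quoted results

We work in the PL category. *Bounded* means at most a computable function of the stated parameters. A complex, path or chain is bounded if its size is. Besides standard facts about surfaces, we use the following.

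1. The 3-sphere can be recognised algorithmically [11, 15].
2. It is decidable whether two vertex-coloured graphs in $S^3$ are related by an orientation-preserving homeomorphism [4]. This includes link equivalence.
3. Let $W$ be a compact connected orientable 3-manifold with toroidal boundary. It is decidable whether a nonzero class in $H^1(W;\mathbb Z)$ is fibred. Indeed, it is nonfibred exactly when the twisted Alexander polynomial of some finite quotient vanishes [5], so one can search simultaneously for such a quotient and for a fibration. Also, homologous fibres are isotopic [17, 18].
4. (Kneser) In a triangulation of $S^3$, the number of disjoint normal spheres, no two normally parallel, is bounded in terms of the number of tetrahedra.

## 2. Patterns

Write $q\le p$ if $q$ is obtained from $p$ by deleting entries, no component disappears, and each surviving maximum or minimum keeps its type. Then $n_q\le n_p$, so $b$, $w$ and $\operatorname{tr}$ are monotone in this order. Sections 3–5 prove the following.

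**Proposition 1.** *Given $L$ and $k$, one can compute a finite list of patterns realised by $L$ such that every realised pattern $p$ with $\operatorname{tr}(p)\le k$ satisfies $q\le p$ for some $q$ in the list.*

**Lemma 2.** *If $y_0<y_1>y_2<y_3>y_4$, then $y_0<y_3$ or $y_4<y_1$.*

*Proof.* Otherwise $y_3\le y_0<y_1\le y_4<y_3$. ∎

**Lemma 3.** *If $L$ realises $q$ and $q\le p$, then $L$ realises $p$.*

*Proof.* Suppose $q\ne p$. Consider a stretch of $p$ that runs from a minimum of $q$ to an adjacent maximum of $q$ and contains deleted entries. Read in a suitable direction, it contains consecutive entries $a<b>c<d$ with $a<d$ and with $b,c$ deleted. This is clear if it has only two deleted entries, and follows from Lemma 2 otherwise.

By induction, $L$ realises $p$ with $b,c$ removed. On the arc from $a$ to $d$, introduce a small zigzag at a height in $(a,d)\cap(c,b)$. Pull its maximum up to $b$ and its minimum down to $c$, along monotone arcs missing the rest of the link. ∎

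*Proof of Theorem A from Proposition 1.* By Lemma 3, $L$ realises $p$ exactly when $q\le p$ for some $q$ in the list for $k=\operatorname{tr}(p)$.

Now let $k$ be the width of any one Morse position of $L$. Since $\operatorname{tr}\le 2b\le w$, a pattern minimising any of these quantities has trunk at most $k$. All three minima are therefore attained on the list. To construct a position with a given realised pattern, enumerate Morse diagrams with that pattern and test them for equivalence with $L$. ∎

## 3. From a Morse position to almost normal spheres

Fix a pattern $p$ realised by $L$ with $\operatorname{tr}(p)\le k$. The parameters in this section are $k$ and the size of the given diagram.

### 3.1 The triangulation

**Lemma 4.** *One can construct a triangulation of $S^3$, not simplicial, in which each component of $L$ consists of two edges, each tetrahedron is embedded, and two tetrahedra sharing a face meet only in that face.*

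*Proof.* Begin with a simplicial triangulation containing $L$ and disjoint thin strips $D_j$. Arrange that $D_j\cap L$ is an arc $\alpha_j\subset\partial D_j$ comprising all but one edge of the $j$th component. Slit $S^3$ open along the interior of $D_j$ and insert a ball, divided into two 3-cells by an equatorial disc. Divide that disc by a single new edge joining the ends of $\alpha_j$, and isotope $\alpha_j$ to this edge.

We have a regular cell complex without bigon faces, in which each component of $L$ has two edges. Star every cell of positive dimension not in $L$ at an interior point, in order of increasing dimension. The resulting simplices are embedded. Apart from the edges of $L$, they are determined by their vertices, and the last assertion follows. ∎

Let $\Gamma\supset L$ be the 1-skeleton. It remains connected when any point is removed. A *puncture* of a sphere is a point of intersection with $\Gamma$. No transverse sphere has exactly one puncture.

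A curve on a sphere is *essential* if it has punctures on both sides. A *compressing disc* misses $\Gamma$ and meets the sphere exactly in its boundary, which is essential. A *bridge disc* has interior missing $\Gamma$ and the sphere, and its boundary consists of a subarc of the interior of an edge and an arc in the sphere. The *trace* of either kind of disc is its intersection with the sphere.

### 3.2 Splittings

A *product* is a pair $(S^2\times I,X\times I)$ with $X$ finite. A *body* is a boundary connected sum of one or more products, formed along discs in the spheres $S^2\times0$ that miss the arcs. These spheres combine to form its *outer sphere*. The spheres $S^2\times1$ are its *inner spheres*. We need three facts.

- **(B1)** Gluing the outer sphere of one body to an inner sphere of another gives a body.
- **(B2)** Attaching a 2-handle along an essential curve in an inner sphere gives a body.
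- **(B3)** Cutting a body along a compressing disc for its outer sphere gives two bodies.

In (B1) one summand is replaced by a body, and in (B2) by a sum of two products. For (B3), fill the inner spheres on one side of the disc with balls and delete the arcs on that side. That side becomes an empty ball, so the result is homeomorphic to the other side. It is also the original body with some summands omitted. We call this the *deletion argument*.

A *cap* is a cone neighbourhood in $(S^3,\Gamma)$ of a point of $\Gamma$, called its *centre*. It is an *edge cap* if the centre is not a vertex. A *block* consists of an *upper* and a *lower* body glued along their outer spheres. The common sphere is called *thick*.

A *splitting* is a finite system of disjoint *thin* spheres, each meeting $\Gamma$, that cuts $(S^3,\Gamma)$ into caps and blocks. These pieces are called *nodes*. Each node is assigned a real *height*, subject to this rule: the nodes adjacent to the upper body of a block are higher than the block, and those adjacent to its lower body are lower. Two caps are never adjacent, since $\Gamma$ has more than two vertices.

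Between consecutive centres, an arc of $\Gamma$ passes through nodes of strictly monotone height. The heights of the caps centred on $L$ therefore form a pattern, the *pattern of the splitting*.

**Lemma 5.** *Some splitting has pattern $p$.*

*Proof.* Put $L$ in the given Morse position. Slide the two vertices on each component to a maximum and a minimum. Keeping $L$ fixed, arrange that every vertex is a local maximum or minimum of $\Gamma$, and that the extrema of $\Gamma$ have distinct heights.

Cut along level spheres between consecutive extremal heights. The top and bottom balls are caps. Each remaining slab consists of a small cap about its extremum and a block. Give each cap the height of its extremum. Give the block a slightly greater height if that extremum is a minimum, and a slightly smaller height if it is a maximum. ∎

Among splittings with pattern $\le p$, choose one minimising
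$$\sum_{H\text{ thick}}3^{|H\cap\Gamma|}.$$
Let $\mathcal F$ be the union of its thin spheres with at least three punctures. For a thick sphere $H$, let $Y_H$ be the closure of the component of $S^3\setminus\mathcal F$ containing $H$. An *upper* or *lower disc* for $H$ is a compressing or bridge disc in $Y_H$ on the corresponding side of $H$.

**Lemma 6.**

(a) *Every thin sphere is incompressible.*

(b) *Every body has at least two summands.*

(c) *Every twice-punctured thin sphere bounds an edge cap of the splitting. After an isotopy fixing $\Gamma$, the surface $\mathcal F$ is normal.*

(d) *No four spheres of $\mathcal F$ are normally parallel.*

(e) *The traces of an upper and a lower disc for $H$ always meet at a point that is not a puncture.*

*Proof.* Each modification below lowers the sum, and either preserves the pattern or decreases it. It therefore contradicts minimality.

(a) The boundary of a cap is incompressible, because the parts of $\Gamma$ on its two sides are both connected. If some thin sphere compresses, an innermost disc argument gives a thin sphere $F$ with a compressing disc $D$ in an adjacent node $Y$. Both nodes adjacent to $F$ are then blocks.

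Cut $Y$ along $D$ into $Y_1$ and $Y_2$. Fill the boundary spheres of $Y$ that lie wholly in $Y_2$, and delete the arcs in $Y_2$. The deletion argument shows that $Y_1$ is a block whose thick sphere has one puncture for each arc in $Y_1$. The same holds for $Y_2$. Give both the height of $Y$, and add a neighbourhood of $D$ to the body across $F$, using (B2). The sum decreases because $3^a+3^b<3^{a+b}$ for $a,b\ge1$.

(b) Suppose the lower body of $H$ is a single product; the other case is symmetric. If the node below is a block, erase $H$ and the intervening thin sphere, using (B1). If it is a cap, then $H$ is incompressible, so its upper body is also a single product. Absorb the whole block into the cap.

(c) Take any subfamily of the thin spheres and isotope it, fixing $\Gamma$, to minimise the number of components of intersection with the faces. By (a), it meets the faces in arcs and the tetrahedra in discs. Either it is normal, or some disc meets an edge twice.

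In the second case an innermost such pair of points gives a bridge disc. The frontier of a neighbourhood of this disc is not a compressing disc. Hence the sphere concerned has two punctures and bounds a ball meeting $\Gamma$ in one unknotted arc. It follows that $\mathcal F$ can be made normal.

A normal sphere has at least three punctures, so each twice-punctured thin sphere bounds such a ball. If the ball contains blocks, replace it by a single cap. Give this cap the height of the first centre encountered along the arc.

(d) Take four consecutive parallel spheres $F_1,\dots,F_4$ of $\mathcal F$. By (c), the region between two consecutive ones is one block together with edge caps. Let $y_0,\dots,y_4$ be the heights of the five nodes met in succession, so that $F_i$ separates those of heights $y_{i-1}$ and $y_i$.

After possibly reversing the numbering, there are $i<j$ with
$$y_{i-1}<y_i,\qquad y_{j-1}<y_j,\qquad y_{i-1}<y_j.$$
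If two consecutive steps have the same direction, use those. Otherwise apply Lemma 2 to the $y_i$ or to their negatives. Erase everything in the product between $F_i$ and $F_j$, and add that product to the node of height $y_{i-1}$. The inequalities give the height rule at $F_j$.

(e) By (b), $H$ has at least four punctures. Suppose first that the traces are disjoint. Replace any bridge disc by the frontier of its neighbourhood, and move the discs off the caps using (a). We obtain disjoint compressing discs $D_+$ and $D_-$ in the two bodies.

Their boundaries cut $H$ into a disc $A$ bounded by $\partial D_+$, an annulus $B$, and a disc $C$. The sphere $F=D_+\cup B\cup D_-$ separates punctures of $A$ from punctures of $C$, so it meets $\Gamma$. It cuts the block into two blocks, as follows. By (B3), the part of the lower body below $A\cup B$ is a body, and it is the lower body of the first block. The upper body of that block is the boundary sum of a collar of $F$ and the part of the old upper body above $A$. The second block is symmetric.

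Give the first block a slightly smaller height than the old block, and the second a slightly greater height. Both new thick spheres have fewer punctures than $H$, so the sum decreases.

Suppose instead that the traces meet only at punctures. Then both discs are bridge discs. They share exactly one endpoint, since $\Gamma$ has no circle component. Cancel them by isotoping $H$ across one of them. By the deletion argument, each side of the new sphere is the old side with its bridge arc deleted. Thus two adjacent edge caps and their summands disappear, and $H$ loses two punctures. ∎

By (d) and Kneser's bound, $\mathcal F$ has boundedly many components. By (c), each $Y_H$ contains only one thick sphere, so the number of thick spheres is bounded too.

Each point of $H\cap L$ lies on a different monotone arc of the pattern, running from below the height of the block to above it. Therefore
$$|H\cap L|\le \operatorname{tr}(p)\le k.$$
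The same bound holds for thin spheres, since each is an inner sphere of a body.

### 3.3 The thick spheres

A *bend* is an arc of intersection with a face that has both ends on one edge.

**Lemma 7.** *Each thick sphere $H$ can be isotoped in $Y_H$, fixing $\Gamma$, so that:*

1. *it meets the faces in arcs, which form boundedly many parallel families;*
2. *each component of its intersection with a tetrahedron meets each edge at most twice;*
3. *these components are discs, except for at most one, which consists of two discs joined by a thin tube parallel to a segment of an edge.*

*Proof.* The *walls* will be either all the faces, or all but one. They cut $S^3$ into *chambers*, which are tetrahedra or an embedded union of two tetrahedra. A trace is *local* if it misses the walls except at its endpoints.

*Step 1: there is a position, transverse to the walls, with either no local traces or both upper and lower local traces.*

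By Lemma 6(b), $H$ compresses on both sides. Shrinking a compressing disc into a tetrahedron gives a position with a local lower trace, and similarly one with a local upper trace. Join them by a generic isotopy in $Y_H$, fixed near $\Gamma$.

The kinds of local trace present can change only at a tangency with a face. If every transverse position has exactly one kind, the kind switches at some tangency. Omit that face from the walls. Both kinds are then present.

*Step 2: removing circles and bends.*

Suppose a circle of intersection is innermost in a wall and inessential in $H$. An isotopy across a ball missing $\Gamma$ removes it. On $H$, this only deletes intersection circles lying in an unpunctured disc, so it does not change which kinds of local trace exist. Repeat as long as possible.

A remaining innermost circle, or an outermost bend, would be the trace of an upper or lower disc lying in a wall. A slight push makes this trace local and disjoint, except at punctures, from any given local trace. This is impossible if there are no local traces, and it contradicts Lemma 6(e) if there are both kinds. So the walls contain no circles or bends.

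By Lemma 6(e), all local traces, if any exist, lie in a single component $Q_0$ of the intersection of $H$ with a chamber.

*Step 3: components that are not discs.*

Cut a chamber $\Delta$ along all disc components of $(H\cup\mathcal F)\cap\Delta$. Suppose one of the resulting balls $\Delta'$ contains further components. Among their boundary curves, at least two are innermost on $\partial\Delta'$. Each innermost curve gives a compressing disc with local trace arbitrarily close to that curve. These traces are disjoint, so they are all of one kind, say upper.

A local lower trace must meet them all. It is therefore an arc $\alpha$ with an endpoint on every innermost curve. Thus there are exactly two innermost curves $c,c'$, and every other curve separates them.

The bridge disc of $\alpha$ contains an edge segment $\beta$ joining $c$ to $c'$. Its interior misses $H\cup\mathcal F$, so $\beta$ lies in $\partial\Delta'$ and there are no other curves. Hence the only further component is $Q_0$, and it is an annulus. It is a tube about an arc in $\Delta'$ whose knot type is that of $\alpha\cup\beta$. This loop bounds a disc, so the tube is unknotted. We may take $Q_0$ to be two discs joined by a thin tube parallel to $\beta$.

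*Step 4: intersections with edges.*

A *chord* is an edge segment of $\Delta$ whose interior misses $H\cup\mathcal F$ and whose ends lie on one component of $(H\cup\mathcal F)\cap\Delta$. Every component separates $\Delta$. So any edge segment with both ends on one component contains a chord.

Components of $\mathcal F\cap\Delta$ meet each edge at most once. Suppose a chord ends on a disc $Q\subset H$. Together with any arc in $Q$ joining its ends, it forms a loop on the boundary of one of the balls $\Delta'$. This loop misses the connected set $c\cup\beta\cup c'$, if that set is present. It therefore bounds a bridge disc in $\Delta'$. It follows that every chord ends on $Q_0$.

Suppose a component meets an edge in three successive points. The two segments between them lie on opposite sides of it, and each contains a chord. The component must then be $Q_0$, and the segments are themselves chords, one upper and one lower.

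If $Q_0$ is a disc, we obtain upper and lower traces meeting only at an endpoint. If $Q_0$ is an annulus, the upper chord lies in the innermost disc bounded by $c$, say. It gives upper traces close to each of the two arcs of $c$ joining its ends, and one of these misses $\alpha$ except possibly at an endpoint. Both cases contradict Lemma 6(e). So every component meets each edge at most twice. In particular there are at most nine chords.

*Step 5: restoring the omitted face.*

Keep the thin tube, if present, close to $\beta$ inside one tetrahedron. Remove circles of intersection between the discs and the omitted face by innermost disc isotopies, fixed near the boundary of the chamber. The face then cuts each disc into discs. Each bend encloses a chord, so there are boundedly many outermost bends, and hence boundedly many parallel families of arcs. ∎

**Proposition 8.** *Let $S$ be the union of $\mathcal F$ and the thick spheres. Then $(S^3,L,S)$ satisfies the hypotheses of Theorem B with $n$ bounded.*

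*Proof.* We have bounded the number of spheres and $|S\cap L|$. The regions $Y_H$ have disjoint interiors, so we may apply Lemma 7 in all of them.

By Lemma 7(1), $S$ cuts each face into rectangles and boundedly many other regions. So the discs in each tetrahedron form boundedly many parallel families. By (2), each disc has boundedly many sides. Enclose each family in a prism and make that prism a cell. Enclose each of the boundedly many standard annuli in a thin product, divide it into prisms, and cellulate its complementary regions. This is a bounded subdivision in which $S$ is normal. ∎

## 4. Proof of Theorem B

A *cellulation* is a regular PL cell decomposition. A closed surface is *normal* if it is transverse to the cells and meets each 3-cell in discs, where each disc meets each edge in at most one point and each 2-cell in at most one arc. Discs in one 3-cell that meet the same edges are *parallel*: they cobound a prism.

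The surface $S$ inherits a cell structure. A subcomplex of $S$ is *small* if it has boundedly many cells. We shall repeatedly change the cellulation of $S^3$ until $S$ itself is small. Throughout, the cellulation stays bounded, $S$ stays normal, and $L$ stays a subcomplex. In each lemma the parameters are the bounds in its hypotheses.

We may make thin prisms about boundedly many normal discs into cells, and subdivide them by vertical walls. So a regular neighbourhood in $S$ of a small subcomplex may always be taken to be a small subcomplex.

### 4.1 Frames

Let $U\subset S\setminus L$ be a compact subsurface that is a subcomplex, has small boundary, and has no closed components. It is planar, and so has bounded topological complexity.

A *frame* for $U$ is a decomposition $S^3=R\cup N\cup E$ into submanifolds with disjoint interiors, as follows.

- $N=U\times[-1,1]$ meets $S$ in $U=U\times0$. Write $U_\pm=U\times\{\pm1\}$.
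- $E$ is an $I$-bundle over a compact surface $B$, and $S\cap E$ is horizontal. It meets $N$ exactly in its horizontal boundary $P$, which lies in the interior of $U_+\sqcup U_-$.
- $R$ contains $L$. Both are subcomplexes of a bounded cellulation of $S^3$ in which $S$ is normal and the vertical boundaries of $N$ and $E$ have product cell structures.

Let $\tau:P\to P$ exchange the ends of the fibres. It reverses the boundary orientation of $P$. Let $\phi:U_-\to U_+$ be the identification through $N$.

**Lemma 9.** *Frames exist, and $R$ may be chosen to contain any given small subcomplex $Z\subset S$ that misses the interior of $U$. If $A\subset U$ is a subsurface with small boundary, it has a frame $(R_A,N_A,E_A)$ with $R\subset R_A$ and $N_A=A\times[-1,1]$, in which the fibres of $E_A$ are unions of fibres of $E$ and $N$.*

*Proof.* Let $N$ be the union of thin prisms about the normal discs of $U$. These prisms cut the 3-cells into regions. There are boundedly many disc types, so all but boundedly many regions are *gaps*: prisms between consecutive parallel discs of $U$.

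Let $R_0$ be the union of the other regions and of the gaps that meet $L$, $Z$ or $\partial U\times[-1,1]$. It has bounded complexity. The remaining gaps meet one another along whole vertical faces and edges, so they can be fibred compatibly, with $S$ horizontal. Enlarge $R_0$ to a regular neighbourhood $R$ in the closure of $S^3\setminus N$, cut out of the adjoining gaps by vertical walls. What remains is $E$. Only boundedly many horizontal discs and vertical walls are needed to make $R$ a subcomplex.

For the last assertion, repeat the construction in a bounded subdivision in which $R$ and $A$ are subcomplexes. Use the prisms and fibres already chosen, and include the cells of $R$ in $R_A$. ∎

Since $P$ is planar with bounded boundary, $B$ has a bounded triangulation extending a subdivision of $\partial B$. Such a triangulation, lifted to $P$ and combined with the cells of $R$, gives bounded cellulations of $U_\pm$.

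Call a homeomorphism between boundedly cellulated surfaces *tame* if it is isotopic rel boundary to an isomorphism between bounded subdivisions. Our maps are cellular on the boundary. For such maps the Alexander method gives an equivalent condition: some bounded system of arcs cutting the domain into discs is sent to arcs homotopic, rel endpoints, to bounded paths.

A frame is *good* if $B$ has a bounded triangulation as above for which $\phi$ is tame. Note that we may change the triangulation by any homeomorphism of $B$ fixing $\partial B$, without changing its size.

**Lemma 10.** *Given a good frame, there is a bounded cellulation of $S^3$ in which $S$ is normal, $U$ is small, and $N$ and $R$ are subcomplexes. On $R$ it is a bounded subdivision of the old cellulation.*

*Proof.* Cellulate $E$ by the prisms over the simplices of $B$. Use the isotopy of $\phi$ to change the product structure of $N$, keeping its vertical boundary and its middle level. The identification of its ends is then an isomorphism between bounded subdivisions. Cellulate $N$ by the corresponding prisms. The surface $S$ is horizontal in every new prism, and $U$ has one disc in each prism of $N$. ∎

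In particular, $Z$ remains small.

### 4.2 Discs and annuli

**Lemma 11.** *If every component of $U$ is a disc or an annulus, every frame for $U$ is good.*

*Proof.* Choose any bounded triangulation of $B$. There is nothing to prove on disc components.

For the $i$th annulus, let $N_i\subset N$ be the corresponding solid torus, let $T_i=\partial N_i$, and let $\lambda_i$ be a boundary curve of the annulus. Join bounded spanning arcs in $U_+$ and $U_-$ by two vertical edges to form a curve $m_i\subset T_i$. Orient it so that $m_i\cdot\lambda_i=1$. Define $n_i$ by
$$[m_i]=n_i[\lambda_i]\quad\text{in }H_1(N_i).$$
This integer does not depend on the orientation of $\lambda_i$. It measures the twisting of $\phi$, so it suffices to make every $n_i$ bounded.

Form a graph with vertices $i$. It has an edge from $i$ to $j$ for each vertical boundary annulus of $E$ whose ends are essential in $T_i$ and $T_j$. Call $i$ *free* if some vertical boundary annulus has one end essential in $T_i$ and the other inessential in $\partial N$.

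A Dehn twist near a component of $\partial B$ lifts to twists of opposite handedness near the two ends of the corresponding annulus. Apply it to the triangulation and to the curves $m_i$. For an edge, this transfers one unit between $n_i$ and $n_j$. At a free vertex it changes $n_i$ alone.

So in a component of the graph with a free vertex, all the $n_i$ can be made zero. In any other component $J$, all but one can be made zero. It remains to bound $\sum_{i\in J}n_i$.

Orient the $\lambda_i$, $i\in J$, so that the annuli representing edges carry them to one another. This is possible: otherwise the annuli along a simple cycle, joined by annuli in the $T_i$, would form an embedded Klein bottle in $S^3$. The $\lambda_i$ then represent a single class $\lambda\in H_1(N\cup E;\mathbb Q)$.

Let $\theta\in H^1(N;\mathbb Q)$ be $1$ on these $\lambda_i$ and zero on the other components of $N$. It takes equal values on the two ends of every vertical boundary annulus. Since $P$ is planar, its homology is generated by boundary curves, so $\theta|_P$ is $\tau$-invariant and extends over $E$. By Mayer–Vietoris, $\theta$ extends over $N\cup E$. Therefore $\lambda\ne0$.

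Write $m=\sum_{i\in J}m_i=m_R+m_P$, with $m_R$ in $\partial R$ and $m_P$ in $P$. For every closed curve $\gamma\subset P$ we have $m_P\cdot\gamma=\theta(\gamma)$. Since $\tau$ preserves $\theta|_P$ and reverses orientation, duality gives $[m_P+\tau m_P]=0$ in $H_1(P,\partial P)$.

Linear algebra in the bounded triangulation of $P$ now shows that $m_P+\tau m_P$ differs by a boundary from a bounded chain in $\partial P$. Also, $m_P-\tau m_P$ differs by a boundary in $E$ from a bounded sum of fibres over $\partial B$. Hence
$$2m=2m_R+(m_P+\tau m_P)+(m_P-\tau m_P)$$
is homologous in $N\cup E$ to a bounded cycle $z$ in $\partial R$. Thus
$$[z]=2\Big(\sum_{i\in J}n_i\Big)\lambda .$$
By the definition of a frame, $N\cup E$ has a bounded cellulation extending that of $\partial R$. In it, $z$ and $\lambda$ are bounded and $\lambda\neq0$. Cramer's rule bounds the coefficient. ∎

### 4.3 The fibred case

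A *collar* in a surface will mean an annulus with one boundary curve on the boundary of the surface.

**Lemma 12.** *Suppose $U$ is connected. Suppose that each $P_\pm=P\cap U_\pm$ is connected and is obtained from $U_\pm$ by removing discs and a collar of each boundary curve. Then the frame is good.*

*Proof.* Put $V=N\cup E$. All we need from $R$ is that $V$ embeds in $S^3$ and has a bounded cellulation extending that of $\partial V$. We prove the lemma in this generality, by induction on the number of boundary curves of $U$. If $U$ is a disc, there is nothing to prove.

*Case 1: some vertical boundary annulus joins a collar to a removed disc.*

Say the collar lies in $U_+$, between $c\subset\partial P_+$ and $d\times1$, where $d\subset\partial U$. Then $d$ bounds a disc in $\partial V$. Attach a 2-handle $D\times[-1,1]$ along $d\times[-1,1]$. The result is homeomorphic to $V$ minus an open ball, so it embeds in $S^3$. It satisfies the hypotheses for $U'=U\cup D$, with the same $E$.

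By induction, choose a triangulation of $B$ making the identification $U'_-\to U'_+$ tame. Adjust a bounded representative so that it is the product identification on $D$. Then $\phi\simeq\kappa\phi_0$, where $\phi_0$ is tame and $\kappa$ is a mapping class of $U_+$ that becomes trivial in $U'_+$. By the Birman exact sequence, $\kappa$ pushes the capping disc around a framed loop. We may instead push the larger disc bounded by $c$, along a loop avoiding all other removed discs and collars.

Cap off the boundary curve of $B$ below $c$. Push the new disc around the projected framed loop, and lift this isotopy to the double cover. It ends at a homeomorphism $g$ of $P$ that commutes with $\tau$ and fixes $\partial P$.

The lifted isotopy pushes two discs. One is bounded by $c$. The other is bounded by $\tau(c)$ and is an ordinary disc in $U_\pm$, so pushing it has no effect on mapping classes of $U_\pm$. Thus $g$, extended by the identity, represents $\kappa$ on $U_+$ and the identity on $U_-$. Replacing the triangulation by its image under $g$ makes $\phi$ tame.

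*Case 2: the vertical boundary annuli join collars to collars and discs to discs.*

Each pair of discs, with its annulus, is a sphere component of $\partial V$. Fill these spheres with balls and extend $E$ over them. We obtain a boundedly cellulated manifold $W\subset S^3$ with toroidal boundary.

Suppose $\tau(P_+)=P_+$. Then the extended $E$ consists of two twisted $I$-bundles, whose zero sections are nonorientable. On each torus of $\partial W$, their boundary curves are parallel and alternate between the two sections. Joining these curves in pairs by annuli gives a closed nonorientable surface in $S^3$, which is impossible. Hence $\tau(P_+)=P_-$, and $W$ fibres over the circle with fibre $U$.

We claim that $(W,U)$ has a bounded triangulation extending a subdivision of $\partial W$. Since $W\subset S^3$, the map $H_2(W,\partial W)\to H_1(\partial W)$ is injective. So the bounded curve system $\partial U$ determines $[U]$. There is a computable finite list of possibilities for the cellulated manifold and this class. By quoted result 3, we can select the fibred classes and find a fibre for each. So $U$ is isotopic to a bounded fibre.

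After an isotopy fixed on $\partial W$, the surface $U$ agrees with that fibre outside a collar of $\partial W$. In each collar component $T\times I$ it consists of parallel spanning annuli. With their boundary prescribed, such families are classified by an integer recording their spiralling. A twist along $T$ changes this integer by the number of annuli. So a homeomorphism fixed on $\partial W$ makes all these integers bounded, which proves the claim.

Give $U$ the resulting triangulation. Every mapping class of $U_+$ has a representative supported in $P_+$. We can therefore choose the bounded triangulation of $B\cong P_+$ so that the projection $U_+\to U$ is tame. It remains to show that $U_-\to U$ is tame.

Let $X$ be $W$ cut along $U$. It is a boundedly triangulated product. Take a bounded path in $U_-$ with ends on the boundary. Homotope it, keeping it bounded, so that it lies in $P_-$ apart from initial and final segments in collars. Push its middle across $E$ to $P_+$, and then use the tameness of $U_+\to U$. This shows that the path is homotopic in $X$ to a bounded path.

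Finally, $X$ belongs to a computable finite list of triangulated products, and a retraction of each onto either end can be found by search. Retracting onto the negative copy of $U$ shows that the projection of our path is homotopic there to a bounded path. Hence $U_-\to U$ is tame, and so is $\phi$. ∎

### 4.4 General planar surfaces

**Proposition 13.** *Let $U$ be connected and as in §4.1. Let $Z\subset S$ be small and disjoint from the interior of $U$. Then the cellulation can be changed so that $U\cup Z$ is small.*

*Proof.* We induct on the number $r$ of boundary curves of $U$. For $r\le2$, use Lemmas 9–11.

Let $r\ge3$, and take the frame $(R,N,E)$ of Lemma 9, with $Z\subset R$. Let $G$ be a regular neighbourhood in $U$ of the normal discs whose prisms meet $R$. It is small and contains $\partial U$. Moreover $(U\setminus G)\times\{\pm1\}\subset P$.

Suppose a frontier curve of $G$ has at least two boundary curves of $U$ on each side. It cuts $U$ into two surfaces, each with small boundary and fewer than $r$ boundary curves. Apply the inductive hypothesis to them in turn. At the first step add the boundary of the second surface to $Z$, and at the second step add the whole first surface.

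Otherwise each frontier curve cuts off a disc or a collar of $U$. Since $r\ge3$, any two of these are nested or disjoint. Let $A$ be the union of the maximal ones, and let $U_0$ be the closure of $U\setminus A$. Then $U_0$ is a component of $G$ or the closure of a component of $U\setminus G$. In the first case $U_0$ is small, and we finish by applying Lemmas 9–11 to $A$, with $U_0$ added to $Z$.

In the second case $A$ contains a collar of every boundary curve. Let $P_\pm$ be the component of $P$ containing $U_0\times\{\pm1\}$. All other components of $P$ lie in $A_+\cup A_-$. Apply Lemmas 10 and 11 to the frame $(R_A,N_A,E_A)$ of Lemma 9. In the new bounded cellulation, $A$ is small, and $R$ and $N_A$ are subcomplexes. There are two possibilities.

*(i) The involution $\tau$ does not preserve $P_+\cup P_-$.* Say $\tau(P_+)\subset A_+\cup A_-$. Then every point of $U_0\times1$ is joined to $N_A$ by a single fibre of $E$. On a fibre of $E_A$, a point of $U_0$ must therefore be the first or last point of $U$. So each new prism of $E_A$ contains at most two discs of $U_0$.

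Likewise, apart from boundedly many discs affected by subdivision, a disc of $U_0$ in a cell of $R_A$ is separated by a single gap from a face of that cell in $A_\pm$. There are boundedly many such faces. Thus $U_0$ is now small, and so is $U=U_0\cup A$.

*(ii) The involution $\tau$ preserves $P_+\cup P_-$.* Let $E_0\subset E$ be the sub-bundle with horizontal boundary $P_+\cup P_-$, and put $V=N\cup E_0$. The boundary of $V$ consists of vertical annuli in $\partial R$ and the surfaces $U_\pm\setminus\operatorname{int}P_\pm\subset A_\pm$. These are subcomplexes of the new cellulation, so $V$ is one too.

Hence $(\overline{S^3\setminus V},N,E_0)$ is a frame for $U$. It satisfies the hypothesis of Lemma 12, because $P_\pm$ is connected, contains $U_0\times\{\pm1\}$, and misses $\partial U_\pm$. Lemmas 12 and 10 finish the proof. ∎

*Proof of Theorem B.* Remove from $S$ small discs about the points of $S\cap L$, and one small disc from each sphere that misses $L$. Apply Proposition 13 to the remaining components in turn. Each time, let $Z$ consist of the removed discs and the components already treated.

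After at most $n$ applications, $S$ has boundedly many normal discs in a bounded cellulation containing $L$. Cut the cells along these discs and subdivide barycentrically. ∎

## 5. The algorithm

Define an *$L$-splitting* as in §3.2, with $L$ in place of $\Gamma$. We now allow spheres that miss $L$, and allow empty balls as caps and as bodies. Caps centred on $L$ must have distinct heights. Forgetting the other edges of $\Gamma$ turns the splitting of §3 into an $L$-splitting with the same pattern.

**Lemma 14.** *The pattern of any $L$-splitting is realised by $L$.*

*Proof.* Given a connected union of blocks, cone off its boundary spheres to obtain a graph in $S^3$. If a boundary sphere bounds a cap, assign its cone vertex the height of that cap. Otherwise assign a fixed height strictly between those of the two adjacent blocks. We show by induction that the graph can be placed in $\mathbb R^3$ with monotone edges and with vertices at the assigned heights. For the union of all blocks, this proves the lemma.

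For one block, place the cones from the upper body side by side above the height of the block, and those from the lower body side by side below it. Join them by a braid near that height. Every gluing of the bodies arises in this way, since the braid group surjects onto the mapping class group of the punctured sphere.

The blocks form a tree. So it remains to join two graphs at an upper vertex of the first and a lower vertex of the second, both at the same height. By level-preserving isotopies, drag the first vertex until it is the unique rightmost point of its graph, and the second until it is the unique leftmost point of its graph. Place the graphs on opposite sides of a vertical plane, touching only at these vertices.

The edges of the first graph arrive from below, and those of the second leave upwards. Replace a small neighbourhood of the common vertex by a monotone braid realising the required gluing. ∎

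The *skeleton* of an $L$-splitting consists of its thick spheres and the thin spheres between blocks. It cuts $(S^3,L)$ into bodies with caps attached. Each such piece is a boundary sum of a ball, some products, and some balls containing one unknotted arc.

We can decide whether a triangulated piece with a designated outer sphere has this form. Cone off its boundary spheres, colour the outer vertex, and use quoted result 2 to compare the graph with the standard model having the same incidences.

Conversely, suppose a sphere system has pieces of this form, consistently labelled upper and lower. Insert one cap on each arc with both ends on a thick sphere. The nodes, their adjacencies, and the cyclic order of the caps along $L$ can all be read from the triangulation. We can therefore list the finitely many patterns given by height assignments obeying the rule of §3.2.

*Proof of Proposition 1.* Compute the bound $n$ of Proposition 8, which depends only on the diagram and on $k$. Enumerate all triangulated triples consisting of a closed 3-manifold, a link and a transverse system of spheres, with at most $f(n)$ simplices. Using quoted results 1 and 2, retain those whose underlying pair is homeomorphic to $(S^3,L)$.

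For each retained triple, try all labellings of the spheres as thick or thin and of the pieces as upper or lower. Whenever the result is the skeleton of an $L$-splitting, list all its patterns. By Lemma 14, every listed pattern is realised by $L$. Orientations do not matter, because a link and its mirror image realise the same patterns.

Finally, suppose $L$ realises $p$ and $\operatorname{tr}(p)\le k$. Section 3 gives a splitting with pattern $q\le p$, whose skeleton is contained in the surface $S$ of Proposition 8. By Theorem B, this skeleton occurs in the enumeration up to homeomorphism. Hence $q$ is listed. ∎

This completes the proof of Theorem A.
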